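# Discontinuous solutions for $p$-Laplace systems with a measurable coefficient, for every $p>2$

Claude

*Autonomous unpublished manuscript*

We study the system

$$\operatorname{div}\big(a(x)|\nabla u|^{p-2}\nabla u\big)=0,\qquad x\in\mathbb R^n,\quad u(x)\in\mathbb R^2,$$

where $a$ is a scalar measurable function lying between two positive constants. Its solutions are Hölder continuous when $p=2$.

We prove that for every $p>2$, however close to $2$, the system has bounded discontinuous solutions in all sufficiently high dimensions. Projecting on an extremal direction reduces the problem to one scalar differential inequality, for which we construct a supersolution.

*Keywords:* De Giorgi–Nash theorem; measurable coefficients; $p$-Laplace systems; singular minimizers

## 1. Introduction

E. De Giorgi [5] and J. Nash [15] proved Hölder continuity for linear elliptic equations with measurable coefficients. O.A. Ladyzhenskaya and N.N. Ural'tseva [8] treated scalar equations of $p$-Laplace type. General systems have discontinuous solutions [6], but K. Uhlenbeck [18] showed that solutions of the $p$-Laplace system are $C^{1,\alpha}$. We refer to G. Mingione [13] for a survey.

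When a coefficient $a(x)$ is inserted in the $p$-Laplace system, Hölder continuity persists if $a$ has vanishing mean oscillation; see C.S. Goodrich and M.A. Ragusa [7]. For measurable $a$, local boundedness follows from M. Meier [10]. In [3], L. Behn *et al.* developed a vectorial De Giorgi method giving boundedness and convex hull properties. These works do not decide whether solutions are continuous for measurable $a$.

We give a negative answer for the whole range $p>2$. One step of our proof resembles an idea of L. Maticiuc, E. Pardoux, A. Răşcanu and A. Zălinescu [9]: if the same operator acts on all components, a system can be handled through scalar inequalities for $\langle u,z\rangle$, with $z$ an extremal direction. They use this to prove uniqueness. We obtain a vector solution from a scalar subsolution and a scalar supersolution.

Several devices in the construction are borrowed. Nonconstant functions that are flat along a curve are due to H. Whitney [19]. Passing an oscillation between two angles to raise its frequency is due to A. Pliś [16] and K. Miller [11]. Nonlocal effects of thin conductors are known in homogenization [4]. The coated ellipsoids come from the theory of composites [12, 17], and the piecewise affine approximation is in the spirit of [14].

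Section 2 states the results. Section 3 passes from the scalar inequality to the system, and Section 4 solves the scalar inequality.

## 2. Main results

Fix $p>2$ and let $\mathbb B$ be the unit ball of $\mathbb R^n$. We consider weak solutions $u\in W^{1,p}(\mathbb B;\mathbb R^2)$ of

$$\operatorname{div}\big(a(x)|\nabla u|^{p-2}\nabla u\big)=0.\tag{1}$$

By convexity, these are the minimizers of $\int a|\nabla u|^p$ for their own boundary values.

The symbols $\lesssim$ and $\approx$ denote bounds up to positive constants; for matrices they refer to all eigenvalues. A *conductivity* is a symmetric positive definite matrix field. Conductivities and fluxes are transformed as densities, so divergence equations keep their form in any coordinates. We identify $\mathbb R^2$ with $\mathbb C$ and put $\mathbb T=\mathbb R/2\pi\mathbb Z$. Outside $Z=\{x_1=x_2=0\}$ we write

$$x=R(e^{i\varphi},x'),\qquad x'\in\mathbb R^{n-2},\qquad \varrho=R/|x|,\qquad \varrho_0=1/(2\sqrt n).$$

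**Definition 1.** *A function $\phi$ and a conductivity $A$ are* tame*, with length $\ell>0$ and amplitude $\alpha>0$, if the following hold uniformly in $x$. The functions $\ell,\alpha$ vary by bounded factors on the ball of radius $c\ell(x)$ about $x$. The rescaled data*

$$\frac{\phi(x+\ell(x)\,\cdot)-\phi(x)}{\alpha(x)},\qquad \Big(\frac{\alpha(x)}{\ell(x)}\Big)^{2-p}A(x+\ell(x)\,\cdot)$$

*are bounded in every $C^j$ on the ball of radius $c$, and the second is $\approx1$. We call $\phi$* uniformly Morse *if the rescaled functions satisfy $|\nabla\phi|+|\det\nabla^2\phi|\gtrsim1$.*

Write

$$L=\operatorname{div}(A\nabla\,\cdot\,),\qquad \mathcal P=L+A\nabla\phi\cdot\nabla\phi .$$

We look for scalar data with the following properties.

(A.1) The set $\Sigma\subset\{\varrho>\varrho_0\}\cup\{0\}$ is closed, contains $0$, and $\mathcal H^{n-1}(\Sigma)=0$. On $\Omega=\mathbb R^n\setminus(\Sigma\cup Z)$, the map $\phi:\Omega\to\mathbb T$ and the conductivity $A$ are smooth, and $L\phi=0$.

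(A.2) The function $W\ge0$ is locally Lipschitz, and $\mathcal P(1+W)\le0$ weakly in $\Omega$.

(A.3) Where $\varrho\le\varrho_0/2$, we have $\phi=\varphi$, $A=\varrho^2|x|^{2-p}I$ and $1+W=C_0(1-n\varrho^2)/\varrho$ for a constant $C_0$.

(A.4) Where $\varrho\ge\varrho_0/4$, the pair $(\phi,A)$ is tame, $\phi$ is uniformly Morse, and $W\lesssim\alpha\lesssim\ell/|x|\lesssim1$.

**Theorem 2 (Reduction).** *Let $n>2p$ and assume* (A.1)–(A.4). *Then, for some measurable $a\approx1$, system (1) has a bounded weak solution with no representative continuous at $0$.*

**Theorem 3 (Existence).** *Data satisfying* (A.1)–(A.4) *exist for all sufficiently large $n$.*

Together they give the main result.

**Theorem 4 (Discontinuity).** *For every $p>2$ there is $n_0(p)$ with the following property. If $n\ge n_0(p)$, there are $\Lambda<\infty$, a measurable $a:\mathbb B\to[1,\Lambda]$ and a bounded weak solution $u\in W^{1,p}(\mathbb B;\mathbb R^2)$ of (1) which is discontinuous at the origin.*

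***Remark 5.*** Adding zero components gives examples in every target dimension $N\ge2$. We do not determine the least $n_0(p)$.

## 3. Proof of the reduction theorem

The following lemma allows us to work with matrix coefficients.

**Lemma 6.** *Let $O$ be bounded and open, and let $u:O\to\mathbb R^2$ be smooth and of rank $2$, with $\nabla u\in L^p$. Suppose that $\operatorname{div}(A\nabla u)=0$ for a smooth conductivity $A\approx|\nabla u|^{p-2}$. Then there are $v\in u+W_0^{1,p}(O)$, as close to $u$ in the uniform norm as we wish, and a scalar $\sigma\approx|\nabla v|^{p-2}$ such that $\mathbf 1_O(\sigma\nabla v-A\nabla u)$ is divergence free in $\mathbb R^n$.*

**Proof.** *Step 1.* We first make $u$ affine and $A$ constant near a given point, say $0$. Choose a local diffeomorphism, tangent to the identity, which makes $u$ affine. Join it to the identity between radii $\rho$ and $2\rho$, and pull back $(u,A)$. This changes $\nabla u$ and $A$ by $O(\rho)$. In suitable linear coordinates $u=(x_1,x_2)+u(0)$ on the inner ball, so the first two rows of $A$ are divergence free there.

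Let $T^{ij}\psi$ have the entry $\partial_i\partial_j\psi$ at $(i,j)$ and $(j,i)$, the entry $-\partial_j^2\psi$ at $(i,i)$, the entry $-\partial_i^2\psi$ at $(j,j)$, and zeros elsewhere. Its rows are divergence free. Subtracting such tensors, with $\psi=O(|x|^3)$, makes $A-A(0)$ diagonal. For $i=1,2$ the remaining $i$th entry is independent of $x_i$, so it too comes from a tensor $T^{i3}\psi$. The other diagonal entries do not affect the flux.

Cut off these entries and all the potentials $\psi$ at radius $\rho$, and subtract the result from $A$. The equation is preserved, $A$ changes by $O(\rho)$, and it becomes constant on the ball of radius $\rho/2$.

By Vitali's theorem, finitely many such operations treat a fixed fraction of $O$. Repeat on the remainder with summable relative errors. By dominated convergence we may assume that $u$ is affine and $A$ is constant on disjoint balls covering almost all of $O$.

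*Step 2.* On one such ball, rotate and normalize $A$ to $\operatorname{diag}(\lambda_i)$ with $2\le\lambda_i\le C$. For $c\in(0,\infty)^n$ let $E_s=\{\sum x_i^2/(c_i+s)<1\}$, $V(s)=\prod(c_i+s)^{1/2}$ and $\theta=V(0)/V(1)$. Given $\tau>0$, put $\Phi(x)=x$ and $\sigma=1+\tau$ in $E_0$. On $\partial E_s$, $0<s\le1$, put $\sigma=1$ and

$$\Phi_i=\gamma_i(s)x_i,\qquad \gamma_i(s)=1+\frac{\tau V(0)}2\int_0^s\frac{dt}{V(t)(c_i+t)} .$$

These are the classical ellipsoidal harmonics of degree one. If $\nu$ is the unit normal to $\partial E_s$, then

$$\nabla\Phi=\operatorname{diag}(\gamma_i)+\tau\frac{V(0)}{V(s)}\,\nu\otimes\nu .$$

Hence $\operatorname{div}(\sigma\nabla\Phi_i)=0$ in $E_1$, and $I\le\nabla\Phi\le(1+2\tau)I$. On $\partial E_1$ the function $\Phi_i/\gamma_i(1)$ equals $x_i$. It has flux $\lambda_i\nu_i$ provided that

$$\frac1{\lambda_i-1}=\frac1{\tau\theta}+m_i(c),\qquad m_i(c)=\frac{V(1)}2\int_0^1\frac{dt}{V(t)(c_i+t)} .\tag{2}$$

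Note that $\sum m_i(c)=1/\theta-1$.

Every positive vector $m$ is of the form $m(c)$. Indeed, for $\kappa>0$ the strictly convex function $\int_0^1V^{-1}+\kappa\,m\cdot c$ has an interior minimizer, continuous in $\kappa$, at which $m(c)$ is proportional to $m$. As $\kappa\to\infty$, $\min c_i\to0$, so $\theta\to0$. As $\kappa\to0$, $\max c_i\to\infty$; since $\theta m_i(c)\le1/(2c_i)$, proportionality gives $\theta\to1$. An intermediate $\kappa$ gives $m(c)=m$.

We can therefore solve (2) with $1/(\tau\theta)=\frac12\min_i(\lambda_i-1)^{-1}$. Then $1/\theta\le n+1$, so $\tau$ is bounded. Fill the ball, up to a null set, with small disjoint homothetic copies of $E_1$. In each, compose $u$ with the corresponding copy of $(\Phi_i/\gamma_i(1))_i$. This preserves the boundary values and the normal flux, and changes $|\nabla u|$ by a bounded factor. $\square$

**Proof of Theorem 2.** Since $L\phi=0$, every projection $\langle e^{i\phi},z\rangle$ lies in the kernel of $\mathcal P$. Their supremum over $|z|=1$, attained at $z=e^{i\phi}$, is the subsolution $1$. We look for a solution $G$ above this envelope.

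Where $\phi=\varphi$ and $A=\varrho^2|x|^{2-p}I$, we have

$$\mathcal P(w/\varrho)=\varrho\big[\operatorname{div}(|x|^{2-p}\nabla w)+(n-1)|x|^{-p}w\big].\tag{3}$$

Thus the equation for $w=\varrho G$ has smooth coefficients on $\mathbb R^n\setminus\Sigma$. For small $c>0$, the function $\max(\varrho,c)$ is a subsolution lying below the supersolution $\varrho(1+W)$. The method of sub- and supersolutions on an exhaustion gives a smooth $G$ with

$$\mathcal PG=0,\qquad \max(1,c/\varrho)\le G\le1+W .$$

Put $u=e^{i\phi}/G$. As a quotient of two solutions, it satisfies

$$\operatorname{div}(G^2A\nabla u)=0,\qquad |\nabla u|^2=G^{-2}|\nabla\phi|^2+G^{-4}|\nabla G|^2 .$$

Where $\varrho<\varrho_0/2$, both $u$ and $G^2A$ are smooth across $Z\setminus\{0\}$. There $|\nabla u|\approx1/|x|$ by interior estimates, and $G^2A\approx|\nabla u|^{p-2}$. Elsewhere, (A.4) and the Schauder estimates for $G-1$ give $\ell|\nabla G|+\ell^2|\nabla^2G|\lesssim\alpha$. Hence $G^2A\approx|\nabla u|^{p-2}$ outside disjoint balls of radius $c\ell$ about the critical points of $\phi$.

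The map $u$ has rank $2$ almost everywhere. Otherwise $d\phi\wedge dG$ would vanish to infinite order at a density point where $d\phi\ne0$. The Taylor series of $G$ there would be a series $\hat G(\phi)$, and the equation would give $\hat G''+\hat G=0$. Some solution $G-\langle e^{i\phi},z\rangle$ would then vanish to infinite order. By Aronszajn's theorem [1], a solution of a second order elliptic equation with smooth real coefficients having such a zero vanishes identically. Since $\Omega$ is connected and $\phi$ is onto, this contradicts $G\ge1$.

Rescale one of the exceptional balls and centre it at $0$. Then $G^2A\approx1$ and $|\nabla u|\approx|x|+\epsilon$, where $\epsilon=|\nabla G(0)|\lesssim1$. Let $\kappa=(p-2)/(n-p)<1$. Push the pair forward by a radial homeomorphism, smooth off $0$ and equal to the identity near the boundary, all of whose principal stretches are $\approx(|x|+\epsilon)^{-\kappa}$. The new gradient and conductivity have sizes $(|x|+\epsilon)^{1+\kappa}$ and $(|x|+\epsilon)^{\kappa(n-2)}$. Since $(1+\kappa)(p-2)=\kappa(n-2)$, the conductivity is now $\approx|\nabla u|^{p-2}$ everywhere.

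We still have $|\nabla u|\lesssim1/|x|$. The centres of the balls, together with $\Sigma$, form a closed $\mathcal H^{n-1}$-null set, which is removable for locally bounded gradients and fluxes. The origin is removable because $p<n$. So $u\in W^{1,p}(\mathbb B)$ is a weak solution.

Finally, $|u|\lesssim\varrho$ near $Z$, whereas $|u|\gtrsim1$ on $\{\varrho\ge\varrho_0\}$. Thus $u$ is discontinuous at $0$, and so is every map uniformly close to it. Apply Lemma 6 on the open set of full measure where $u$ is smooth and of rank $2$, and take $a=\sigma|\nabla v|^{2-p}$. $\square$

## 4. Proof of the existence theorem

We start from a phase $\phi$ which is flat along a fractal cone. We then insert long, thin, almost insulated wires, which carry away the flux produced by the potential in $\mathcal P$. Put

$$D=3+\frac{48p(p+3)}{p-2},\qquad b=\frac{p-2}{p-1},\qquad \nu=\frac3{n-4},$$

$$k=n-3,\qquad g=\frac kp,\qquad q=k+2g,\qquad \mu=\frac{bg}{2(p+3)} .$$

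The dimension $n$ is large in terms of $p$. After $n$ we choose, in this order, a small $h$, a large $X_*$ and a small $\delta$. Constants may depend on parameters already chosen, but never on the wire. They are independent of $\delta$ until Step 3 of Section 4.5.

### 4.1. The background phase

Assouad's theorem [2] states that a doubling metric space, with its distance raised to a power in $(0,1)$, has a bi-Lipschitz embedding in some Euclidean space. So for large $n$ there is $\gamma:\mathbb T\to\mathbb R^{n-3}\times\{0\}$ with $|\gamma|\le1$ and $|\gamma(c)-\gamma(c')|\approx|c-c'|^{1/D}$. Let $\Sigma$ be the closed cone $\{x'=\gamma(\varphi)\}$. Its dimension is $D+1<n-1$.

**Lemma 7.** *There is a pair $(\phi,A)$ satisfying* (A.1), *with $\phi=\varphi$ and $A=\varrho^2|x|^{2-p}I$ for $\varrho\le2\varrho_0$. The level sets of $\phi$ are graphs over $(R,x')$. Put*

$$\mathbf x=x'-\gamma(\phi),\qquad \zeta=|\mathbf x|,\qquad \ell=R\zeta .$$

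*For $\varrho\ge\varrho_0/4$ the pair is tame with length $\ell$ and amplitude $\zeta^D$, and $|\nabla\phi|\approx\zeta^D/\ell$.*

**Proof.** On the graph $\Gamma$ of $\gamma$, increments of $\varphi$ are bounded by the $D$th power of the distance. Whitney's extension gives $\psi$ near $\Gamma$, equal to $\varphi$ on $\Gamma$, with $|\nabla^j\psi|\lesssim\operatorname{dist}(\cdot,\Gamma)^{D-j}$ for $j\ge1$. Use $s=\varphi-\psi$ and $x'$ as coordinates near $\Gamma$, and let $z$ be the last component of $x'$. The function

$$\Delta=\Big(\int_{\mathbb T}\big(s^2+|x'-\gamma(c)|^2\big)^{-(D+1)/2}dc\Big)^{-1}$$

is a regularized distance to $\Gamma$, increasing in $|s|$ and in $|z|$. Let $F=F(\Delta)$ be smooth and nondecreasing, equal to $(\Delta/\Delta_0)^{D-1}$ for $\Delta\le\Delta_0/2$ and to $1$ for $\Delta\ge\Delta_0$. Set

$$\phi=\psi+sF,\qquad j=\partial_z(zF^{p-1})\,\partial_s-\partial_s(zF^{p-1})\,\partial_z .$$

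Away from $\Gamma$ these are $\varphi$ and $\partial_\varphi$. We have $\operatorname{div}j=0$, $|j|\lesssim F^{p-1}$ and

$$j\cdot\nabla(sF)=F^p\big(1+s\,\partial_s\log F+(p-1)z\,\partial_z\log F\big)\ge F^p .$$

Also $|\nabla\psi|\lesssim\Delta_0^{D-1}F$ where $\Delta\le\Delta_0$. For small $\Delta_0$ it follows that $j\cdot\nabla\phi\approx F^p$ and $\partial_\varphi\phi\approx|\nabla\phi|\approx F$.

The level set $\{\phi=c\}$ is thus a Lipschitz graph through $(c,\gamma(c))$, so $\Delta\lesssim\zeta$. Conversely, $\phi$ differs by $O(\Delta^D)$ from the parameter of a nearest point of $\Gamma$, so $\zeta\lesssim\Delta$.

Take the flux $R^{n-p}j$ in the coordinates $(\log R,\varphi,x')$ and call it $J$ in Euclidean coordinates. Put $A=J\otimes J/(J\cdot\nabla\phi)+|\nabla\phi|^{p-2}\Pi$, where $\Pi$ projects on $(\nabla\phi)^\perp$. Near $Z$, interpolate with $\varrho^2|x|^{2-p}I$ by a function of $\varrho$. Both fluxes there are rotation invariant multiples of $\partial_\varphi$, so $L\phi=0$ persists. $\square$

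### 4.2. Placing the wires

In this subsection distances refer to the metric $|dx|/\ell$. The direction $\mathbf x/\zeta\in S^{n-3}$ and $\log\zeta$ are locally $1/D$-Hölder for this metric, and Lipschitz on each level set of $\phi$.

Let $\Xi$ be a maximal $h$-separated subset of $S^{n-3}$. Choose a maximal $h$-separated family $x_i$ among the points which have direction in $\Xi$ and lie within $Ch$ of $\{\varrho\ge\varrho_0\}$. It is $C'h$-dense in $\{\varrho\ge\varrho_0\}\setminus\Sigma$. Denote by $R_i,P_i,\zeta_i,\ell_i,\theta_i$ the values of $R,\phi,\zeta,\ell,\mathbf x/\zeta$ at $x_i$.

Fix a unit tangent vector $e_\theta$ at each $\theta\in\Xi$. Given a tangent vector $w_i\perp e_{\theta_i}$ with $|w_i|\le h^2$, the $i$th *wire* is the curve

$$\phi=P_i,\qquad R=R_i+\ell_i(X-1),\qquad \ell=\ell_iX^{1/D},\qquad \frac{\mathbf x}\zeta=\exp_{\theta_i}\Big(w_i+\frac h4(1-X^{-\nu})e_{\theta_i}\Big),$$

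for $X\ge1-h$. Along it,

$$\zeta=\frac{X^{1/D}}{X-1+1/\zeta_i},\qquad \zeta^D\le X\zeta_i^D,\qquad \zeta^D\lesssim X^{1-D}\qquad(X\ge1).\tag{4}$$

The wires stay in $\{\varrho>\varrho_0/2\}$ and form a locally finite family in $\Omega$.

On $\{\phi=P_i\}$ use the coordinates $X$ and $v=(\mathbf x-\mathbf x_i(X))/\zeta(X)$, where $\mathbf x_i(X)$ is the position of the wire. Extend them as constants along the flux lines, and put $\eta=(\phi-P_i)/\zeta_i^D$. For a small $c_0$ independent of $h$, define the disc

$$\mathcal D_i=\{\eta=0,\ |v|^2+(X-1)^2\le c_0^2h^2\}.$$

Let $\mathcal T_i$ be the tube about the wire of radius $\varepsilon(X)=\delta X^{-D\nu}$.

**Lemma 9.** *After displacing the $x_i$ by at most $h^2$, we can choose the $w_i$ so that, for small $\delta$, the tubes are pairwise disjoint and $\mathcal T_i$ stays at a uniformly positive distance from $\mathcal D_j$ for $j\ne i$.*

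**Proof.** Directions on the discs are within $h/16$ of $\Xi$. Directions on a wire are at distance at least $h/8$ from $\Xi$ once $X^\nu\ge2$. The part $X^\nu\le2$ has bounded length, so it approaches boundedly many discs. Adjusting the values $P_i$ one at a time, we obtain $|P_i-P_j|\gtrsim\zeta_i^D$ for all such pairs. This proves the assertion about discs.

Call $i,j$ *$N$-neighbours* if, for some admissible $w_i,w_j$, their wires come within a fixed small distance at parameters in $[2^{N-1},2^{N+2}]$. By (4), this implies

$$\ell_j\approx\ell_i,\qquad |R_j-R_i|\lesssim2^N\ell_i,\qquad |P_j-P_i|\lesssim2^N\zeta_j^D .$$

So each $i$ has $O(4^N)$ such neighbours. Choose the $w_i$ successively so that $|w_i-w_j|\ge c2^{-\nu N}$ for all $N$-neighbours and all $N\ge0$. This is possible for small $c$, because the excluded set in $\mathbb R^{n-4}$ has measure $\lesssim c^{n-4}\sum4^N8^{-N}$.

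If two tubes met at parameters $X\le X'$, the two directions would differ by $O(\delta^{1/D}X^{-\nu})$. For small $\delta$ this forces $\theta_i=\theta_j$, $X'\le2X$ and $|w_i-w_j|\lesssim\delta^{1/D}X^{-\nu}$, a contradiction. $\square$

### 4.3. The cross-section of a wire

Let $y\in\mathbb R^k$, $|y|\le9$, and put

$$z_1=10+y_1,\qquad z_2=10+y_2,\qquad d=\tfrac12(1-|y|^2),\qquad l=(d^2+r^2)^{1/2}.$$

Below, $f_r$ will be the amplitude of $\phi$. The unit sphere acts as an insulating wall with a hole of size $r$.

**Lemma 10.** *There is $r_0>0$ such that, for $0<r\le r_0$, there are positive functions $f_r,\omega_r,\Psi_r$ and conductivities $B_r$ with the following properties, uniformly in $r$.*

(a) *$r^{2q/(p-1)}\lesssim f_r\lesssim l$, $f_r(0)\approx r^{(2q-g)/(p-1)}$ and $B_r\approx\omega_r\approx(f_r/l)^{p-2}$. The functions $f_r,\omega_r,B_r$ are smooth, and repeated applications of $l\nabla$ and $r\partial_r$ do not increase their order of magnitude. Moreover, $|r\partial_r\log\omega_r|\le5q$.*

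(b) *For $|y|\ge7$ we have $f_r=z_1$, $\omega_r=z_1z_2$, $B_r=\omega_rI$ and $\Psi_r=1-Crz_1$.*

(c) *$\operatorname{div}(B_r\nabla f_r)\gtrsim\omega_rf_r/l^2$.*

(d) *$(f_r/l)^2\lesssim\Psi_r\le2$, and $r^{-\mu}\Psi_r$ is smooth and independent of $r$ near $y=0$. Locally, $\Psi_r$ is the minimum of at most two smooth functions $\Psi$ of $(y,r)$, each satisfying $|(r\partial_r)^j\Psi|\lesssim\Psi$ and*

$$\operatorname{div}(B_r\nabla\Psi)\le-cr\,\omega_r\Psi+Cr^\mu\omega_r .$$

(e) *On $\{|y|\le9\}\times\mathbb R$ there are a smooth $f(y,t)>0$ and a smooth conductivity $B$ with $\operatorname{div}(B\nabla f)>0$. The pair equals $(z_1,z_1z_2I)$ if $|y|\ge7$ or $t\le-2$, and equals $(f_{r_0},B_{r_0}\oplus\omega_{r_0})$ if $t\ge1$.*

**Proof.** Fix a unit vector $e$. Write $\rho=|y-e|$, $\bar\rho=(\rho^2+r^2)^{1/2}$ and $d=r\sinh s$. In the unit ball, $d\le\rho$ and $\nabla\log d\cdot\nabla\log\rho=\rho^{-2}-1/(2d)$. For $w=d^{a_1}\rho^{-a_2}$ and $\psi=d^{c_1}\rho^{-c_2}$ this gives

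$$\frac{\operatorname{div}(w\nabla\psi)}{w\psi}=\frac{c_1(c_1+a_1-1)|y|^2}{d^2}+\frac{c_2(c_2+a_2+2-k)-Q}{\rho^2}+\frac{Q/2-kc_1}{d},\tag{5}$$

where $Q=2c_1c_2+a_1c_2+a_2c_1$. We shall also use

$$\operatorname{div}(e^{\lambda\Theta(f)}B\nabla f)=e^{\lambda\Theta(f)}\big[\operatorname{div}(B\nabla f)+\lambda\Theta'(f)B\nabla f\cdot\nabla f\big].\tag{6}$$

If $\Theta'\ge0$, this weight never destroys positivity. For large $\lambda$ it produces positivity on a compact set where $\Theta'(f)>0$, provided positivity holds at the critical points of $f$.

*Step 1: the interior.* Let $\mathcal L=\operatorname{div}(l^{2-p}\nabla\,\cdot\,)$. Call $H>0$ *strict* where $\mathcal LH\gtrsim l^{-p}H$. Strictness survives relatively small $C^2$ perturbations at scale $l$. Define

$$H=H_++H_-,\qquad H_+=r^qe^{-qs},\qquad H_-=c_*r^qe^{gs}(r/\bar\rho)^q .$$

Since $\mathcal Le^{-as}=l^{-p}e^{-as}\big(a^2+a(p-1)\tanh s+O(l)\big)$, both $H_+$ and $H_+^b$ are strict for $|d|\le2d_0$, if $d_0$ and $r_0$ are small.

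For $s\ge s_0$ with $s_0$ large, $l$ and $H_-$ are small relative perturbations of $d$ and of a multiple of $d^g\rho^{-q}$. The three coefficients in (5) are then

$$g(g+1-p),\qquad pq,\qquad 2g^2-q(p-2)/2 .$$

They are positive for large $k$, so $H_-$ is strict there. If in addition $d\le c\rho$ with $c$ small, then $H_-^b$ is strict too, because the first term of (5) dominates.

Choose $c_*$ so small that $H_-$ is a small perturbation of $H_+$ for $s\le s_0$. For $d\ge d_0$ we have $H_+/H_-\lesssim r^g$. Thus $H$ is strict on $\{d\ge-2d_0\}$. Moreover, $H^b$ is a convex, increasing, $1$-homogeneous function of $(H_+^b,H_-^b)$, so it is strict on the part where $s\le s_0$ or $d\le c\rho$.

Put $f_r=H^{1/(p-1)}$ and $w=(f_r/l)^{p-2}$. Then

$$\operatorname{div}(w\nabla f_r)=\frac{\mathcal LH}{p-1},\qquad \operatorname{div}(w\nabla\log H)=\frac{\mathcal LH^b}{b}.\tag{7}$$

In the unit ball, $r^{2q}\lesssim H\lesssim r^q$. This gives (a) and (c) on $\{d\ge-2d_0\}$, for the conductivity $wI$.

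*Step 2: the exterior.* On $\{-2d_0\le d\le-d_0\}$, $H$ converges smoothly to $|2d|^q$ as $r\to0$. Interpolate to that limit there; strictness is preserved. Continue by $f_r=F(|y|)+\chi(|y|)y_1$. Here $F'>0$ up to $4$, $F(2)=4$, $F(3)=5$ and $F=10$ beyond $4$, while $\chi$ increases from $0$ to $1$ on $[2,3]$. Then $0<f_r\le z_1$.

A new critical point must lie on the negative $y_1$-axis, with $\chi>0$. The Hessian there is positive in directions tangent to the sphere. By a partition of unity, we can therefore extend $wI$ to a conductivity $B^0$, independent of $r$ for $d\le-2d_0$, with $\operatorname{tr}(B^0\nabla^2f_r)>0$ at every critical point. Adjoin a positive $tt$-entry extending $w$ in the same way.

For (e), put $f=\theta(t)f_{r_0}+(1-\theta(t))z_1$. We take $\theta$ rising from $0$ to $1$ inside $[0,1]$, with $\theta'>0$ where $0<\theta<1$, and with $-\theta''\ge K(1-\theta)$ where $\theta\ge\frac12$. There is no critical point with $\theta<1$, since $\nabla f_{r_0}=\nabla z_1$ wherever $f_{r_0}=z_1$.

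Fix a small $c_1$ with $\{f_r\le2c_1\}\subset\{d\ge-d_0\}$. On $\{f\le2c_1\}$ we have $\theta\ge\frac12$, and for large $K$,

$$\operatorname{div}(B^0\nabla f)=\theta\operatorname{div}(w\nabla f_{r_0})+O(1-\theta)-w\theta''(z_1-f_{r_0})>0 .$$

Apply (6) with $\Theta=0$ on $[0,c_1]$ and $\Theta'>0$ beyond. We obtain $B^1$, for which the divergence is positive everywhere, both for $f$ and uniformly for the $f_r$.

To arrange (b), take a smooth $\varpi(y,t)\in[0,1]$, radial and nondecreasing in $y$ and independent of $t\ge0$. We require it to vanish exactly on $\{|y|\le5,\ t\ge-1\}$, and to equal $1$ if $|y|\ge7$ or $t\le-2$. The field

$$E=z_1z_2\big[\partial_3(y_3\varpi)e_1-\partial_1(y_3\varpi)e_3\big]$$

has first component and divergence $\gtrsim\varpi$. Add to it a small multiple of $B^1\nabla f$, cut off where $\frac13\le\varpi\le\frac23$. The sum has positive divergence. Where $\varpi>0$, its first component is positive and $f=z_1$. It can thus be written as $B\nabla f$, where $B$ is a smooth conductivity, block diagonal in $(y,t)$, equal to a constant multiple of $B^1$ where $\varpi=0$ and to $z_1z_2I$ where $\varpi=1$. The same construction for $f_r$ gives $B_r\oplus\omega_r$.

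*Step 3: the function $\Psi_r$.* In the unit ball put

$$\Psi'=K(r/\rho)^\mu\big[\rho/d+c_2(\rho/d)^{bg/2}\big].$$

Let $\mathcal R=\{d\ge C_1r(\bar\rho/r)^{q/(q+g)}\}$ with $C_1$ large. On $\mathcal R$, the weight $w$ is a small relative perturbation of a multiple of $d^{bg+2-p}\rho^{-bq}$. For the first summand of $\Psi'$, the first two coefficients in (5) are

$$p-bg,\qquad bq-(\mu-1)\Big(\frac{2k}{p(p-1)}-\mu-p-1\Big).$$

Both are negative for large $k$. For the second summand, the first coefficient is negative and dominates where $d/\rho$ is small. Elsewhere this summand is a small perturbation of the first, if $c_2$ is small. Hence, on $\mathcal R$,

$$\operatorname{div}(w\nabla\Psi')\le-cw\Psi'/d^2+Cr^\mu w,$$

the last term accounting for the region $d\approx1$. Outside $\mathcal R$ we have $\bar\rho/d\gtrsim(\bar\rho/r)^{1/(p+3)}$. Since $bg/2=(p+3)\mu$, a large $K$ gives $\Psi'\ge3$ there.

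Where $\Psi'\ge\frac12$, either $d\le c\rho$ or $\rho\le Cr$. In the first case, and also for $-d_0\le d\le0$, (7) gives $\operatorname{div}(w\nabla\log H)\gtrsim w$. The second region is compact after rescaling by $r$. There $H\approx r^q$, and the divergence is positive at critical points because $H$ is strict. Apply (6) to $\log(H/r^q)$, with a bounded $\Theta$. We obtain a function $\Phi$ of $\log(H/r^q)$, with bounded derivatives, such that $\operatorname{div}(w\nabla\Phi)\gtrsim w$ in all these regions.

Cut $\Phi$ off where $c_1/2\le f_r\le c_1$, and add a large multiple of $f_r$. By (c), the resulting $\tilde\Phi$ satisfies $\operatorname{div}(B_r\nabla\tilde\Phi)\gtrsim\omega_r$ outside the unit ball and wherever $\Psi'\ge\frac12$. Also $|\tilde\Phi|\lesssim\log(1/r)$. Set

$$\Psi_r=\min(1-r\tilde\Phi,\ \Psi'),$$

with $\Psi'=+\infty$ outside the unit ball. In the unit ball, $(f_r/l)^2\lesssim r^{2q/(p-1)-2}\le r^\mu\lesssim\Psi_r$. This proves (d). $\square$

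### 4.4. Inserting the wires

Fix a wire; $\ell,\zeta,\varepsilon$ now denote their values on it. In the coordinates $(\eta,v,X)$ the flux is parallel to $\partial_\eta$ and independent of $\eta$. Replace $v_1$ by the primitive of the flux density with respect to $v_1$. Then apply $X$-dependent linear maps to $\eta$ and $v$ separately, translate, and reparametrize $X=X(t)$. We obtain coordinates $(\xi,t)\in\mathbb R^{n-1}\times\mathbb R$ on $\mathcal T_i$, whose unit has Euclidean length $\approx\varepsilon^2\ell$, with

$$\phi=P_i+\alpha_0(t)\xi_1,\qquad A\nabla\phi=\kappa(t)\alpha_0(t)\,\partial_{\xi_1},\qquad \alpha_0\approx\varepsilon^2\zeta^D .$$

The linear maps are chosen so that the $\xi\xi$-block of $A/\kappa$ is $I$ on the wire. That block is then $I+O(\varepsilon)$ in the tube, and derivatives of $A/\kappa$, $\log\kappa$ and $\log\alpha_0$ are $O(\varepsilon^2)$. The parameter $t$ is normalized by

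$$\kappa\,\frac{dX}{dt}=\mathcal C(X):=\frac{(\zeta^D/\ell)^{p-2}(\varepsilon^2\ell)^{n-1}}{\ell_i}.$$

Then $\beta:=X^{-1}dX/dt\approx\varepsilon^2X^{1/D-1}$, so for large $n$,

$$\delta^2X^{-1}\lesssim\beta\lesssim\delta^2X^{-1/2}.\tag{8}$$

Write

$$\xi=(z_1\sin\vartheta_1,\ z_1\cos\vartheta_1,\ z_2\sin\vartheta_2,\ z_2\cos\vartheta_2,\ y_3,\dots,y_k).$$

The translation is chosen so that the wire is $\{y=0,\ \vartheta=0\}$. The set $\{|y|\le9\}$ lies in $\{|\xi|<24\}$.

*A standard conductivity.* Let $\chi(|\xi|)$ equal $1$ up to $30$ and $0$ beyond $31$. Let $\theta(t)$ rise from $0$ to $1$ for $2X_*\le X\le3X_*$. Replace $A$ by

$$(1-\chi\theta)A+\chi\theta\kappa I+\chi\,\frac{(\theta\kappa\alpha_0')'}{\alpha_0}\,\partial_{\vartheta_1}\otimes\partial_{\vartheta_1}.$$

The last term is relatively small. The change of flux is divergence free, since $\partial_{\vartheta_1}^2\xi_1=-\xi_1$.

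*The oscillating phase.* Let $t=0$ correspond to $X=4X_*$. Take $r(X)$ smooth, equal to $r_0$ for $X\le5X_*$ and proportional to $X^{-6/\mu}$ for $X\ge6X_*$, with $0\le-Xr'/r\le6/\mu$. Let $(f,B)$ be the pair of Lemma 10(e), continued by $(f_r,B_r\oplus\omega_r)$. Put

$$\mathcal M=(\kappa\alpha_0)^{-1}\operatorname{div}_{y,t}\big(\kappa B\nabla(\alpha_0\,\cdot\,)\big).$$

For small $\delta$, Lemma 10 gives $\lambda:=\mathcal Mf/f\approx\omega_r/l^2$.

Let $M$ be a large integer and $\tau=\chi_1\log(99/l)/\log M$. The cutoff $\chi_1$ equals $1$ near $\mathcal K=\{|y|\le7,\ t\ge-2\}$ and is supported in $\{|y|<9,\ t>-3\}$. Let $\chi_0$ be smooth and positive exactly on $(-1,1)$, with $\chi_0(0)=1$. Redefine

$$\phi=P_i+\alpha_0\sum_{j\ge0}f_j\sin\Theta_j,\qquad f_j=\chi_0(\tau-j)\tilde f_j,\tag{9}$$

where $\Theta_j=M^j\vartheta_1$ for even $j$ and $\Theta_j=M^j\vartheta_2$ for odd $j$. Each $\tilde f_j$ is a small relative perturbation of $f$ at scale $l$, to be chosen below.

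Where $j<\tau<j+1$, only $F=(f_j,f_{j+1})$ is present. Derivatives of $\tau$ at scale $l$ are $O(1/\log M)$. Hence $\mathcal MF=\lambda F+E$, with $|E|/(\lambda|F|)$ as small as we wish. The symmetric matrix

$$S=\lambda I+\frac{E\otimes F+F\otimes E}{|F|^2}-\frac{(E\cdot F)\,F\otimes F}{|F|^4}$$

satisfies $SF=\mathcal MF$. In the variables $(\Theta_j,\Theta_{j+1})$, take the angular operator with matrix

$$\begin{pmatrix}S_{11}&0\\0&S_{22}\end{pmatrix}+S_{12}\begin{pmatrix}\sin\Theta_j\sin\Theta_{j+1}&2\cos\Theta_j\cos\Theta_{j+1}\\2\cos\Theta_j\cos\Theta_{j+1}&\sin\Theta_j\sin\Theta_{j+1}\end{pmatrix}.$$

The divergence form operator of the last matrix sends $\sin\Theta_j$ to $-\sin\Theta_{j+1}$, and conversely. Let $B^{\rm ang}\approx\omega_r$ be the matrix of the whole angular operator in the variables $\vartheta$. Then $A=\kappa(B\oplus B^{\rm ang})$ satisfies $L\phi=0$.

On $\{\tau=j\}$ the neighbouring modes vanish to infinite order. The only discontinuity of $B^{\rm ang}$ there is in the entry of the unused angle, which passes from $\lambda M^{2-2j}$ to $\lambda M^{-2-2j}$. To remove it, add $(M^4-1)\lambda F^\perp\otimes F^\perp/|F|^2$ to $S$, cut off inside $\{f_{j+1}\le M^{-5}f_j\}$. This changes neither $SF$ nor the smallness of $S_{12}/\lambda$. The same device matches the standard conductivity on $\{\tau=0\}$. The new pair is smooth and tame, with length $\varepsilon^2\ell\,l$ and amplitude $\alpha_0f$.

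*The Morse condition.* Outside $\mathcal K$ we have $f=z_1$ and $\tau$ small, so there are no critical points. Where $j<\tau<j+1$, critical points of $\phi$ lie over those of $f_j\pm f_{j+1}$, and are nondegenerate if the latter are. On a ball of radius $cl$, add affine functions to the $\tilde f_j$. For almost every choice, these critical points are nondegenerate by the parametric Sard theorem, and $\nabla f_j\ne0$ on the null set $\{\tau=j\}$.

The rescaled data on such balls form a $C^\infty$-precompact family, and the level sets of $\tau$ are null in every limit. So a perturbation of any prescribed small size, cut off in the doubled ball, achieves a uniform Morse constant on the ball. Cover $\mathcal K$ by finitely many families of balls with disjoint doubles. Treat the families in turn, each perturbation being too small to spoil the preceding ones. Then $\phi$ is uniformly Morse.

Two consequences of (9) will be used. The wire still lies in the regular part of $\{\phi=P_i\}$. Functions independent of $\vartheta$ do not see $B^{\rm ang}$.

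### 4.5. The supersolution

For $v$ in any Euclidean space, put

$$N(v,\eta)=|v|^2+\eta^2+\bar\chi\big(|(v,\eta)|\big)\,|\eta| .$$

Here $\bar\chi\ge0$ is smooth, supported in $[0,c_0]$, a positive constant near $0$, and $|\bar\chi'|\le1$. Off the disc $\{\eta=0,\ |v|\le c_0\}$, the function $N$ is smooth, its Hessian is bounded, and $|\nabla N|\gtrsim1$.

*Step 1: the background.* In this step $(\phi,A)$ is the pair of Lemma 7. On the ball $\{|(v,X-1,\eta)|\le C_2h\}$ define

$$V_i=\min(\zeta_i,1)^{2D}\big(2-e^{-\lambda N((v,X-1)/h,\ \eta/h)}\big).$$

For large $C_2$ and $\lambda$, both independent of $h$, we have $LV_i\lesssim-h^{-2}A\nabla\phi\cdot\nabla\phi$ off $\mathcal D_i$. So $1+V_i$ is a strict supersolution there when $h$ is small.

The prefactors of overlapping balls have ratio $1+O(h^{1/D})$. After division by the prefactor, there is $c>0$ such that $\min_iV_i\le2-c$ on $\{\varrho\ge\varrho_0\}$, while $V_i\ge2-c/2$ on the boundary of its ball. On $\{\varrho\le\varrho_0\}$ add the function $V_\infty=C_0(1-n\varrho^2)/\varrho-1$, normalized to equal $2-3c/4$ at $\varrho=\varrho_0$. By (3), $1+V_\infty$ is a strict supersolution.

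Let $V$ be the regularized minimum of these functions, obtained by mollifying the concave function $\min$ evenly, with widths $c'\min(\zeta_i,1)^{2D}$. It is smooth off the discs and equals $V_i$ near $\mathcal D_i$. Off the discs, $1+V$ is a supersolution, and for $\varrho\ge\varrho_0/4$,

$$V\approx\zeta^{2D},\qquad \mathcal P(1+V)\lesssim-A\nabla\phi\cdot\nabla\phi .\tag{10}$$

*Step 2: the tubes.* We now use the pair of Section 4.4 and the coordinates $(\xi,t)$. Put

$$U_1=\delta^{-1}X\zeta^{2D},\qquad U_2=\delta^{-6}X^{-3}\zeta^{2D}.$$

By (4), $U_2$ is a multiple of $X^{-1}(X-1+1/\zeta_i)^{-2D}$, and so decreases. Let $\mathcal F=\mathcal C\omega_r|dU_2/dX|$. The numbers $\nu n$ and $q/\mu$ are bounded independently of $n$. Hence, for $X\ge5X_*$ and large $n$,

$$X\,\partial_X\log\mathcal F\ge\frac{n-1}D-C(p)\ge1 .\tag{11}$$

In $\{|\xi|\le30\}$ it follows that $LU_2\lesssim-\kappa\omega\beta^2U_2$. Here $\omega=\omega_r$ for $|y|\le9$, and $\omega=1$ elsewhere.

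Extend $f$ and $\Psi=\Psi_{r(X)}$ by the formulas of Lemma 10(b). Let $Y(|\xi|)>0$ be smooth and superharmonic, equal to $1$ for $|\xi|\le25$ and proportional to $|\xi|^{-n/2}$ for $|\xi|\ge30$. Let $\chi_2(X)$ fall from $1$ to $0$ on $[5X_*,6X_*]$. With a small constant $c_3$, define

$$T=(U_1+U_2)Y+\chi\big[U_1(\Psi-1)-V-c_3\chi_2U_2f\big].$$

We check $V+T$ in three regions.

(i) Let $X\ge5X_*$ and $|\xi|\le30$. The term $V$ cancels. By Lemma 10(c) and (d),

$$\frac{L(V+T)}{\kappa\omega}\le-(cr-C\beta^2)U_1\Psi+Cr^\mu U_1-(c-Cc_3)\beta^2U_2 .$$

By (8), $\beta^2\ll r$ and $r^\mu U_1\lesssim\delta\beta^2U_2$. The right side is thus $\lesssim-rU_1\Psi-\beta^2U_2$.

The potential, divided by $\kappa\omega$, is $\lesssim\alpha_0^2\Psi$. We have $\alpha_0^2\ll rU_1$ for small $\delta$. By (4), $\alpha_0^2\lesssim\beta^2X^{4-2D}\ll\beta^2$ for large $X_*$. Therefore

$$\mathcal P(1+V+T)\lesssim-\kappa\omega\beta^2U_2 .\tag{12}$$

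(ii) Let $|\xi|\ge30$. Then $L((U_1+U_2)Y)\lesssim-\kappa(U_1+U_2)Y/|\xi|^2$. This absorbs the product of $T$ with the potential. It also absorbs all other terms in $\{30\le|\xi|\le31\}$, if $r_0,c_3,\delta$ are small.

(iii) Let $X_*\le X\le5X_*$. Here $U_2\gg U_1\gg V$. The term $U_2(Y-c_3\chi f)$ dominates, and Lemma 10(e) gives $LT\lesssim-\kappa U_2Y/(1+|\xi|^2)$.

The singularities of $\Psi$ and $-z_1$ have the favourable sign, so these inequalities hold weakly.

We now cut $T$ off. At $|\xi|\approx1/\varepsilon$, the error relative to the margin in (10) is $O(\delta^{-6}X\varepsilon^{n/2-2})$. This is small, since $D\nu(n/2-2)\ge1$.

At the beginning of the tube, multiply $T$ by $\chi_3^{40}$, where $\chi_3(X)$ rises from $0$ to $1$ on $[X_*,2X_*]$. Where $\chi_3\ge\delta^{1/3}$, the error is $O(\delta^{1/3})$ times the margin in (iii). Elsewhere it is $O(\delta^{12}\kappa U_2)$, which is absorbed by (10).

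Doing this in every tube gives a positive $W_1$, with $1+W_1$ a strict supersolution off the discs.

*Step 3: a groove along each wire.* The kinks of $W_1$ on the discs have the wrong sign. We shall drain their flux along the wires, and for this the supersolution must decrease along them.

Fix $i$, and normalize lengths, $\phi-P_i$ and $W_1$ by $\ell_i$, $\zeta_i^D$ and $\zeta_i^{2D}$. On bounded ranges of $X$ the resulting data form a precompact family, so the choices below are uniform in $i$. Near the wire use coordinates $(\eta,v,X)$ in which it is the $X$-axis and $\eta=(\phi-P_i)/\zeta_i^D$. We take those of Section 4.2 near $\mathcal D_i$, and $v=(y,\vartheta_2)$ for $X\ge6X_*$.

On the wire, $\partial_XW_1<0$ for $1-c_0h\le X<1$. For $X\ge6X_*$ and small $v$, the function $W_1=U_1\Psi+U_2$ has negative $X$-derivative and tends to $0$. So there is a smooth $m(X)\ge0$ such that $W_1-m$ is positive and has negative derivative on the wire for $X\ge1-c_0h$. We take $m$ to be the square of a smooth function, and positive exactly on a bounded interval. Its left end lies in $(1-c_0h,1)$ and its right end beyond $6X_*$. Define

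$$W_2=W_1-m(X)\,\Theta\big(N(v/\epsilon,\eta/\epsilon)\big),\qquad \Theta(s)=e^{-\lambda s/(1-s)}\mathbf 1_{s<1}.$$

For large $\lambda$, off the kink of $N$,

$$L(m\Theta)\ge c\epsilon^{-2}m\Theta''-C\epsilon^{-1}|m'\Theta'|-C(|m'|+|m''|)\Theta .$$

The right side is $\ge-o(1)$ as $\epsilon\to0$, because $m'^2/m$ and $m''$ tend to $0$ at the ends of the interval. For small $\epsilon$, therefore, $W_2>0$ and $1+W_2$ is a strict supersolution off the compact set

$$\mathcal S=\mathcal D_i\cup\{\eta=0,\ |v|\le c_0\epsilon,\ X\in\operatorname{supp}m\}.$$

From each point of $\mathcal S$ there is a path in $\{\eta=0\}$, eventually parallel to the wire, along which $W_2$ has negative derivative. Indeed, $\partial_XW_2<0$ for $|v|\le c\epsilon$. The same holds for all $|v|\le\epsilon$ near the ends of $\operatorname{supp}m$ and beyond its right end. At the other points of $\mathcal S$, $W_2$ decreases as $v$ moves radially towards $0$. On $\mathcal D_i$ this follows from the form of $V_i$, and elsewhere from the slope $\gtrsim1/\epsilon$ of the groove. We concatenate these motions and round the corners.

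*Step 4: drainage.* Extend each path slightly backwards and take a thin flow box about it. Switch on a flux along the box, increasing strictly at the starting point and constant further on. Finitely many boxes give a flux $E_0=\sum_\iota\sigma_\iota e_\iota$ on $\{\eta=0\}$ with

$$\sigma_\iota\ge0,\qquad e_\iota\cdot\nabla W_2<0\ \text{ on }\operatorname{supp}\sigma_\iota,\qquad \operatorname{div}E_0\ge0,\qquad \operatorname{div}E_0\ge1\ \text{ on }\mathcal S .$$

For large $X$, $E_0$ is parallel to $\partial_X$ and independent of $X$.

Take $X_1$ large. By (4) and Lemma 10(a), the normalized amplitude $\alpha_0f/\zeta_i^D$ on the wire is comparable to a function which decreases to $0$ and varies by a bounded factor on $[X_1,2X_1]$. Let $\eta_1$ be a small fixed multiple of its value at $X_1$. Our coordinates then cover $|\eta|\le2\eta_1$ up to $X=2X_1$.

In the formula for $W_2$, replace $|\eta|$ by a smooth function which agrees with it for $|\eta|\ge\eta_1$. Call the result $W$. Only the slab $\{|\eta|\le\eta_1\}$ over $\mathcal S$ is affected, and there $\mathcal P(1+W)\le C/\eta_1$. For large $X_1$ we still have $W>0$ and $e_\iota\cdot\nabla W<0$.

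Let $\chi_4(\eta/\eta_1)$ equal $1$ for $|\eta|\le\eta_1$ and $0$ for $|\eta|\ge2\eta_1$. Let $\chi_5(X)$ fall from $1$ to $0$ on $[X_1,2X_1]$. Add to $A$ the smooth nonnegative tensor

$$A_1=\frac K{\eta_1}\,\chi_4\chi_5\sum_\iota\sigma_\iota\,\frac{e_\iota\otimes e_\iota}{-e_\iota\cdot\nabla W}.$$

The $e_\iota$ are tangent to the level sets of $\phi$. So $A_1\nabla\phi=0$, and neither $L\phi$ nor the potential changes. On the other hand,

$$\operatorname{div}(A_1\nabla W)=-\frac K{\eta_1}\,\chi_4\operatorname{div}(\chi_5E_0).$$

For large $K$, independent of $X_1$, this cancels the error over $\mathcal S$. The only new positive term is $O(K/(\eta_1X_1))$, on $X_1\le X\le2X_1$. In the present coordinates, the margin (12) there is $\gtrsim\mathcal F/(\eta_1X_1)$. By (11), $\mathcal F\gtrsim X_1$. A large $X_1$ therefore gives $\mathcal P(1+W)\le0$.

*Step 5: conclusion.* By Lemma 9, these operations can be carried out on all wires at once. Conditions (A.1)–(A.3) then hold. The tensors $A_1$ preserve tameness, because $X_1$ does not depend on the wire. In the outer part of a tube, we take as length the Euclidean distance to the wire and keep the background ratio $\alpha/\ell$. The bound $\alpha\lesssim\ell/|x|$ follows from Lemma 7 and $f_r\lesssim l$.

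It remains to show that $W\lesssim\alpha$. Outside the tubes, $W\lesssim\zeta^{2D}\lesssim\zeta^D$. Inside them, (4) gives

$$W\lesssim X\zeta^{2D}\lesssim\zeta^DX^{2-D}.$$

Our choice of $D$ gives $12q/(\mu(p-1))\le D-3$, and $2D\nu\le1$ for large $n$. By Lemma 10(a),

$$\alpha\gtrsim\varepsilon^2\zeta^Dr^{2q/(p-1)}\gtrsim\zeta^DX^{-1}X^{3-D}=\zeta^DX^{2-D}.$$

This proves (A.4), and with it Theorems 3 and 4. $\square$

## References

[1] Aronszajn, N. (1957). A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. *J. Math. Pures Appl.* **36** 235–249.

[2] Assouad, P. (1983). Plongements lipschitziens dans $\mathbb R^n$. *Bull. Soc. Math. France* **111** 429–448.

[3] Behn, L., Diening, L., Nowak, S. and Scharle, T. The De Giorgi method for local and nonlocal systems. arXiv:2404.04063.

[4] Camar-Eddine, M. and Seppecher, P. (2002). Closure of the set of diffusion functionals with respect to the Mosco-convergence. *Math. Models Methods Appl. Sci.* **12** 1153–1176.

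[5] De Giorgi, E. (1957). Sulla differenziabilità e l'analiticità delle estremali degli integrali multipli regolari. *Mem. Accad. Sci. Torino* **3** 25–43.

[6] De Giorgi, E. (1968). Un esempio di estremali discontinue per un problema variazionale di tipo ellittico. *Boll. Un. Mat. Ital.* **1** 135–137.

[7] Goodrich, C.S. and Ragusa, M.A. Hölder continuity of weak solutions of $p$-Laplacian PDEs with VMO coefficients. arXiv:2005.04608.

[8] Ladyzhenskaya, O.A. and Ural'tseva, N.N. (1968). *Linear and Quasilinear Elliptic Equations*. New York: Academic Press.

[9] Maticiuc, L., Pardoux, E., Răşcanu, A. and Zălinescu, A. Viscosity solutions for systems of parabolic variational inequalities. arXiv:0807.4415.

[10] Meier, M. (1982). Boundedness and integrability properties of weak solutions of quasilinear elliptic systems. *J. Reine Angew. Math.* **333** 191–220.

[11] Miller, K. (1974). Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients. *Arch. Rational Mech. Anal.* **54** 105–117.

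[12] Milton, G.W. (2002). *The Theory of Composites*. Cambridge: Cambridge Univ. Press.

[13] Mingione, G. (2006). Regularity of minima: an invitation to the dark side of the calculus of variations. *Appl. Math.* **51** 355–425.

[14] Müller, S. and Šverák, V. (1999). Convex integration with constraints and applications to phase transitions and partial differential equations. *J. Eur. Math. Soc.* **1** 393–422.

[15] Nash, J. (1958). Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.* **80** 931–954.

[16] Pliś, A. (1963). On non-uniqueness in Cauchy problem for an elliptic second order differential equation. *Bull. Acad. Polon. Sci.* **11** 95–100.

[17] Tartar, L. (1985). Estimations fines des coefficients homogénéisés. In *Ennio De Giorgi Colloquium* 168–187. Boston: Pitman.

[18] Uhlenbeck, K. (1977). Regularity for a class of non-linear elliptic systems. *Acta Math.* **138** 219–240.

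[19] Whitney, H. (1935). A function not constant on a connected set of critical points. *Duke Math. J.* **1** 514–517.
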